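# One line suffices: the parallel postulate and the Burns–Knieper conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Ge proved that a complete Riemannian plane is Euclidean if Playfair's axiom holds for all lines and all points. We show that, in the absence of conjugate points, it suffices that the axiom hold for *one* line at a set of points of upper density at least 1/2. It also suffices that it hold at *one* point for a set of lines of upper density at least 1/2. The constant 1/2 is optimal. As a consequence we prove the 1991 conjecture of Burns and Knieper: a plane without conjugate points that is foliated by geodesics at finite Hausdorff distance from each other is flat. We also compute the limit of the intersection probability studied by Chen and Ge, for every plane without conjugate points.

## 1. Introduction

Throughout, $M$ is a smooth, complete, simply connected Riemannian surface without conjugate points. No curvature bound is assumed. A *line* is an unoriented complete geodesic. We call $(x,\ell)$ a *Playfair pair* if $x\notin\ell$ and exactly one line through $x$ is disjoint from the line $\ell$.

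Fix $p\in M$ and let $m$ be the Liouville measure on the space of lines. Write $\Gamma_r$ for the set of lines meeting the open ball $B(p,r)$, and $X_\ell$ for the set of lines meeting $\ell$. Put
$$
m_r=m(\Gamma_r),\qquad A(r)=\operatorname{Area}B(p,r),\qquad \Theta=\liminf_{r\to\infty}\frac{2A(r)}{r^2}.
$$
The number $\Theta$ does not depend on $p$ and may be infinite. Let $P(r)$ be the probability that two lines meet when they are drawn independently from $\Gamma_r$ with law $m/m_r$.

### Previous results

The question whether the parallel axiom forces a Riemannian plane to be flat goes back to Knieper; see [BK, Cr, BE]. The existence half of the axiom excludes conjugate points [BK, 1.7]. Ge, Guijarro and Solórzano [GGS] answered the question for planes admitting total curvature.

Chen and Ge [CG] answered it in general. They proved that $M$ is flat if and only if $\limsup_{r\to\infty}P(r)=1$. This hypothesis concerns asymptotically all pairs of lines, so their theorem does not apply when parallels are controlled for only one line.

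A problem of that kind was posed by Burns and Knieper [BK]; see [GG, Conjecture 1.1].

> **Conjecture.** If $M$ has a foliation by lines, any two of which are at finite Hausdorff distance, then $M$ is flat.

Burns and Knieper obtained flatness when every line belongs to such a foliation. Ge and Guijarro [GG] proved the conjecture when $M$ admits total curvature, and when $M$ satisfies the visibility axiom at a point. The conjecture cannot be proved one strip at a time, since Burns [Bu] showed that the flat strip theorem fails for surfaces without conjugate points.

We use the following two results, together with standard integral geometry.

**Theorem A** (Bangert–Emmerich [BE, Theorem 1]). *We have $\Theta\ge2\pi$, with equality if and only if $M$ is flat.*

**Theorem B** (Chen–Ge [CG, Propositions 3.1 and 3.2, Theorem 4.1]). *Suppose $\Theta<\infty$. Then, as $r\to\infty$,*
$$
2A(r)/r^2\to\Theta,\qquad \operatorname{Length}(\partial B(p,r))/r\to\Theta,
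$$
*and $(M,d/r,p)$ converges in the pointed Gromov–Hausdorff sense to the Euclidean cone of total angle $\Theta$, pointed at its vertex.*

### New results

We use the convention $1/\infty=0$.

**Theorem 1.** *Suppose $M$ is not flat. Then for every line $\ell$ and every point $p$,*
$$
\text{(a)}\qquad \limsup_{r\to\infty}\frac{\operatorname{Area}\{x\in B(p,r):(x,\ell)\text{ is a Playfair pair}\}}{A(r)}\le\frac{\pi}{\Theta}<\frac12,
$$
$$
\text{(b)}\qquad \limsup_{r\to\infty}\frac{m\{\gamma\in\Gamma_r:(p,\gamma)\text{ is a Playfair pair}\}}{m_r}\le\frac{\pi}{\Theta}<\frac12 .
$$
*For each $\Theta\in(2\pi,\infty)$, the constant $\pi/\Theta$ is optimal in both statements.*

In particular, Playfair's axiom for a single line, or at a single point, forces $M$ to be Euclidean.

**Theorem 2.** *The Burns–Knieper conjecture is true. More generally, suppose there is a line $\ell$ such that every point of $M$ lies on a line $\gamma$ with*
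$$
d(\gamma(t),\ell)=O(|t|^{1/2})\qquad(|t|\to\infty),
$$
*where the implied constant may depend on $\gamma$. Then $M$ is flat. It is enough that such lines cover a set of upper area density at least $1/2$.*

The next theorem replaces the criterion of Chen and Ge by an exact formula, which holds for each line separately.

**Theorem 3.** *For every $M$,*
$$
\lim_{r\to\infty}\ \sup_{\ell\in\Gamma_r}\left|\frac{m(\Gamma_r\cap X_\ell)}{m_r}-\frac{2\pi}{\Theta}\right|=0 .
$$
*Consequently*
$$
\lim_{r\to\infty}P(r)=\frac{2\pi}{\Theta}=\lim_{r\to\infty}\frac{\pi r^2}{A(r)},
$$
*and $M$ is flat if one line meets almost every line.*

Finally, let $b^\pm(x)=\lim_{t\to\infty}\bigl(d(x,\ell(\pm t))-t\bigr)$ be the Busemann functions of a unit-speed line $\ell$, and put $\beta_\ell=b^++b^-\ge0$.

**Theorem 4.** *For every line $\ell$,*
$$
\liminf_{r\to\infty}\frac1r\max_{\overline B(p,r)}\beta_\ell\ \ge\ 2\sin\kappa,\qquad \kappa=\min\Bigl\{\frac{\Theta-2\pi}{4},\frac\pi2\Bigr\}.
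$$
*The bound is optimal for every $\Theta$. In particular, $M$ is flat if $\beta_\ell$ grows sublinearly for one line $\ell$.*

There are two main new steps. Proposition 2.3 shows that the lines meeting both a ball of radius $r$ and a given line have measure at most $40r$. This handles $\Theta=\infty$. For finite $\Theta$, Proposition 3.4 controls the angular extent of an *entire* line, whereas Gromov–Hausdorff convergence sees only bounded parts of it after rescaling.

## 2. Lines meeting a ball and a line

Every exponential map of $M$ is a diffeomorphism. Hence lines are isometric copies of $\mathbb R$, distinct lines meet at most once and transversally, and each line bounds two convex open half-planes. All geodesics below have unit speed.

If $x\notin\ell$, the directions of the rays from $x$ that meet $\ell$ form an open arc containing no antipodal pair. Its length, the *visual angle*, is at most $\pi$. It equals $\pi$ exactly when $(x,\ell)$ is a Playfair pair. The visual angle is lower semicontinuous, so the sets in Theorem 1 are Borel.

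We normalize $m$ so that $dm=\sin\alpha\,d\alpha\,ds$ for lines crossing a curve at arclength $s$ and angle $\alpha\in(0,\pi)$. The lines through a given point form a null set. The formulas of Crofton and Santaló [Sa, Chapter 19] read
$$
m\{\gamma:\gamma\text{ separates }x\text{ from }y\}=2d(x,y),\qquad dm\,dt=dA\,d\alpha, \tag{1}
$$
where $t$ is arclength on the line and $\alpha\in\mathbb R/\pi\mathbb Z$ is its direction. A line in $\Gamma_r$ has length at most $2r$ in $B(p,r)$ and at least $2r$ in $B(p,2r)$. Therefore
$$
\pi A(r)\le 2r\,m_r\le\pi A(2r). \tag{2}
$$

For a line $\gamma$ not through $p$, let $H_\gamma$ be the open half-plane bounded by $\gamma$ that does not contain $p$. Crofton's formula and inclusion–exclusion give
$$
m\{\gamma:x,y\in H_\gamma\}=d(p,x)+d(p,y)-d(x,y). \tag{3}
$$
Orient $\gamma$ counterclockwise about $p$, and let $q(\gamma)$ be its first point nearest to $p$. This is a Borel choice. With $\gamma(0)=q(\gamma)$, put
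$$
e_\gamma(s)=d(p,\gamma(s))+d(p,\gamma(-s))-2s\ \ge0\qquad(s\ge0).
$$

The following estimate is due to Chen and Ge [CG, Lemmas 2.2 and 2.3], up to the constant.

**Lemma 2.1.** *Let $F\subset\Gamma_r$ be Borel. The pairs in $F\times F$ that meet have measure at most $16r\,m(F)$. Those that meet outside $B(p,r+s)$ have measure at most $8\int_F e_\gamma(s)\,dm$.*

*Proof.* For $x\ne p$, let $F_x\subset(-\pi/2,\pi/2]$ be the set of directions of the lines of $F$ through $x$, measured from the radial direction. The pairs meeting in a Borel set $D$ have measure
$$
N(D)=\int_D\int_{F_x}\int_{F_x}|\sin(\alpha-\alpha')|\,d\alpha'\,d\alpha\,dA .
$$
By symmetry, this is twice the integral over $|\alpha'|\le|\alpha|$. Moreover,
$$
\int_{-|\alpha|}^{|\alpha|}|\sin(\alpha-\alpha')|\,d\alpha'=2\sin^2\alpha .
$$
Along $\gamma$ we have $\sin^2\alpha=1-h'^2$, where $h(t)=d(p,\gamma(t))$. Thus (1) gives
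$$
N(D)\le4\int_F\int_{\{t:\gamma(t)\in D\}}(1-h'^2)\,dt\,dm .
$$
Use $1-h'^2\le2(1-h')$ for $t>0$ and $1-h'^2\le 2(1+h')$ for $t<0$. Then
$$
\int_{s\le|t|\le T}(1-h'^2)\,dt\le2\bigl(e_\gamma(s)-e_\gamma(T)\bigr)\le2e_\gamma(s).
$$
The first assertion follows from $e_\gamma(0)\le2r$. The second follows because $\gamma(t)\notin B(p,r+s)$ implies $|t|\ge s$. ∎

**Lemma 2.2.** *If $H_\gamma\cap H_\sigma\ne\emptyset$, then $\gamma$ meets $\sigma$, or $\sigma\subset H_\gamma$, or $\gamma\subset H_\sigma$.*

*Proof.* The segment from $p$ to a point of $H_\gamma\cap H_\sigma$ crosses each line once. Suppose the lines are disjoint and, say, $\gamma$ is crossed first. Then $\sigma$ has a point in $H_\gamma$, so $\sigma\subset H_\gamma$. ∎

**Proposition 2.3.** *For every line $\ell$ and every $r>0$, we have $m(\Gamma_r\cap X_\ell)\le40r$.*

*Proof.* Discard $\ell$ and the lines through $p$. If $\gamma$ meets $\ell$, then $H_\gamma$ contains one of the two ends of $\ell$. Let $F\subset\Gamma_r\cap X_\ell$ be the family corresponding to one fixed end. Lemma 2.2 applies to every pair in $F\times F$.

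Fix $\sigma\in F$. If $\sigma\subset H_\gamma$, then $\gamma$ separates $p$ from $q(\sigma)$. By (1), such lines $\gamma$ have measure at most $2r$. Hence the disjoint pairs in $F\times F$ have measure at most $4r\,m(F)$. Lemma 2.1 now gives
$$
m(F)^2\le 16r\,m(F)+4r\,m(F).
$$
Since $m(F)$ is finite by (2), we get $m(F)\le20r$. Add the bounds for the two ends. ∎

## 3. Lines in a plane of quadratic area growth

In this section $2\pi<\Theta<\infty$. Let $\Sigma=\mathbb R/\Theta\mathbb Z$, with distance written $|\theta-\phi|$. Let $(C,d_C)$ be the Euclidean cone over $\Sigma$, with polar coordinates $(\rho,\theta)$. By Theorem B and (2), there is a constant $C_0$ such that
$$
m_t\le C_0t\qquad\text{for all }t>0. \tag{4}
$$

### 3.1. Polar coordinates

For each $r$, choose a diffeomorphism $v_r:\Sigma\to T^1_pM$ such that $\theta\mapsto\exp_p(rv_r(\theta))$ has constant speed. Define a homeomorphism
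$$
\Psi_r:C\to M,\qquad \Psi_r(\rho,\theta)=\exp_p\bigl(r\rho\,v_r(\theta)\bigr).
$$

**Lemma 3.1.** *As $r\to\infty$, we have $d(\Psi_rx,\Psi_ry)/r\to d_C(x,y)$ uniformly on bounded sets.*

*Proof.* It suffices to prove this along a subsequence of any sequence $r_i\to\infty$. By Theorem B, there are pointed Gromov–Hausdorff approximations $f_i:(M,d/r_i)\to C$ with errors tending to zero on bounded sets.

The loops $\Psi_{r_i}(1,\cdot)$ have speed $1+o(1)$ for $d/r_i$. By the Arzelà–Ascoli argument, a subsequence of $f_i\circ\Psi_{r_i}(1,\cdot)$ converges uniformly to a 1-Lipschitz map $\lambda$ from $\Sigma$ to the unit circle of $C$, which is a copy of $\Sigma$.

The map $\lambda$ is onto, because a point at distance $(1+o(1))r_i$ from $p$ is within $o(r_i)$ of $\partial B(p,r_i)$. A surjective loop of degree zero in $\Sigma$ has length at least $2\Theta$. So $\lambda$ has nonzero degree and, being 1-Lipschitz, is an isometry. After composing $f_i$ with an isometry of $C$, we may assume $\lambda=\mathrm{id}$.

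Now let $\theta_i\to\theta$. Every subsequential limit of the maps $\rho\mapsto f_i\Psi_{r_i}(\rho,\theta_i)$ is a minimizing ray from the vertex through $(1,\theta)$. The only such ray is $\rho\mapsto(\rho,\theta)$. Hence $f_i\circ\Psi_{r_i}\to\mathrm{id}$ uniformly on bounded sets, which proves the lemma. ∎

Put $\Omega=(0,\infty)\times\Sigma$. For $z=(a,\phi)\in\Omega$, define
$$
u_z(\theta)=a^{-1}\cos\min\{|\theta-\phi|,\pi/2\},\qquad L_z=\{(\rho,\theta):\rho\,u_z(\theta)=1\}.
$$
The curves $L_z$ are exactly the complete geodesics of $C$ that miss the vertex. The unique point of $L_z$ nearest to the vertex is $z$.

For a line $\gamma\subset M$ not through $p$, define its *coordinates at scale $r$* by
$$
z_r(\gamma)=(a_r(\gamma),\phi_r(\gamma))=\Psi_r^{-1}(q(\gamma))\in\Omega .
$$
Put $u^r_\gamma(\theta)=1/\rho$ if $\Psi_r(\rho,\theta)\in\gamma$, and $u^r_\gamma(\theta)=0$ if there is no such $\rho$. This function is continuous, since $\gamma$ is a closed subset of $M$ and meets radial rays transversally. The open arc $J_r(\gamma)=\{u^r_\gamma>0\}$ is the *shadow* of $\gamma$. We have
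$$
\Psi_r(\rho,\theta)\in H_\gamma\iff\rho\,u^r_\gamma(\theta)>1 .
$$
For distinct lines $\gamma$ and $\sigma$, there is at most one $\theta$ with $u^r_\gamma(\theta)=u^r_\sigma(\theta)>0$.

**Lemma 3.2.** *Suppose $r_i\to\infty$ and $z_{r_i}(\gamma_i)\to z=(a,\phi)\in\Omega$. Then $u^{r_i}_{\gamma_i}\to u_z$ uniformly. Moreover, for each $T>0$,*
$$
e_{\gamma_i}(Tr_i)/r_i\to2\sqrt{T^2+a^2}-2T\le a^2/T .
$$

*Proof.* By Lemma 3.1, the curves $c_i(t)=\Psi_{r_i}^{-1}\gamma_i(r_it)$ subconverge locally uniformly to an isometric embedding $c:\mathbb R\to C$. The point $c(0)=z$ is nearest to the vertex, so $c$ parametrizes $L_z$. This gives the second assertion.

Let $\theta_i\to\theta$. If $u_z(\theta)>0$, the intermediate value theorem gives points of $c_i$ with angle $\theta_i$ that converge to the point of $L_z$ with angle $\theta$. Thus $u^{r_i}_{\gamma_i}(\theta_i)\to u_z(\theta)$.

If $u_z(\theta)=0$, suppose that $u^{r_i}_{\gamma_i}(\theta_i)\ge\varepsilon>0$ along a subsequence. The points of $c_i$ with angle $\theta_i$ then have bounded parameters. They subconverge to a point of $L_z$ with angle $\theta$, but no such point exists. ∎

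Since the sequences are arbitrary, these approximations are uniform over all lines whose coordinates lie in a fixed compact subset of $\Omega$. The same remark will apply to Proposition 3.4.

### 3.2. Equidistribution

We write $|\cdot|$ also for Lebesgue measure on $\Sigma$ and for the measure $da\,d\phi$ on $\Omega$.

**Proposition 3.3.** *The measures $\nu_r=r^{-1}(z_r)_*m$ converge vaguely to $da\,d\phi$ on $\Omega$. Moreover, $m_r/r\to\Theta$.*

*Proof.* By (4), we have $\nu_r\{a<t\}\le C_0t$ for all $t$. So the second assertion follows from the first, and it suffices to identify an arbitrary subsequential vague limit $\nu$.

Fix $\theta_1,\theta_2$ with $0<|\theta_1-\theta_2|<\pi$, and let
$$
W=\{z:u_z(\theta_1)>0,\ u_z(\theta_2)>0\}.
$$
The map $z\mapsto(1/u_z(\theta_1),1/u_z(\theta_2))$ is a homeomorphism from $W$ onto $(0,\infty)^2$. For $s=(s_1,s_2)\in(0,\infty)^2$, put
$$
Q(s)=\{z:s_ju_z(\theta_j)>1,\ j=1,2\},\qquad F_r(s)=\{\gamma:s_ju^r_\gamma(\theta_j)>1,\ j=1,2\},
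$$
$$
G(s)=s_1+s_2-d_C\bigl((s_1,\theta_1),(s_2,\theta_2)\bigr).
$$
Developing the cone identifies $W$ with the set of Euclidean lines meeting two rays, and $da\,d\phi$ with Euclidean Liouville measure. Formula (3) in the Euclidean plane gives $|Q(s)|=G(s)$. Formula (3) in $M$, together with Lemma 3.1, gives $m(F_r(s))/r\to G(s)$.

If $K\subset Q(s)$ is compact, Lemma 3.2 shows that $z_r^{-1}(K)\subset F_r(s)$ for large $r$. Hence $\nu(Q(s))\le G(s)$.

Conversely, fix $0<\lambda<1$ and $\varepsilon>0$. Lines of $F_r(\lambda^2s)$ have $a_r\le s_1$. By Lemma 3.2, for large $r$ each of them either has $a_r<\varepsilon$ or has coordinates in the compact set
$$
\{z:a\ge\varepsilon,\ \lambda s_ju_z(\theta_j)\ge1,\ j=1,2\}\subset Q(s).
$$
Therefore $\lambda^2G(s)\le C_0\varepsilon+\nu(Q(s))$. Letting $\lambda\to1$ and $\varepsilon\to0$ gives $\nu(Q(s))=|Q(s)|$.

The sets $Q(s)$ correspond to the rectangles $(0,s_1)\times(0,s_2)$. So $\nu=da\,d\phi$ on $W$. Finitely many sets $W$ cover $\Omega$. ∎

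We will often use the following consequence.

**(E)** *Let $r_i\to\infty$, let $U\subset\Omega$ be open, and let $F_i$ be Borel families of lines. Suppose that for every compact $K\subset U$ we have $z_{r_i}^{-1}(K)\subset F_i$ for large $i$. Then $\liminf m(F_i)/r_i\ge|U|$.*

### 3.3. Convergence of shadows

Uniform convergence of the functions $u_\gamma^r$ does not bound their supports. A line might keep turning at distances much larger than $r$. We show that even one such line would force too many distant intersections among other lines.

**Proposition 3.4.** *Suppose $r_i\to\infty$ and $z_{r_i}(\gamma_i)\to z=(a,\phi)\in\Omega$. For every $\delta\in(0,\pi/2)$ and all large $i$,*
$$
\{\theta:|\theta-\phi|\le\tfrac\pi2-\delta\}\ \subset\ J_{r_i}(\gamma_i)\ \subset\ \{\theta:|\theta-\phi|<\tfrac\pi2+\delta\}.
$$

*Proof.* The first inclusion follows from Lemma 3.2. For the second, take $\phi=0$ and omit $r_i$ from the notation for $u$ and $J$. Choose $\eta>0$ with $5\eta\le\delta$ and $3\eta<\Theta-2\pi$. Put
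$$
\theta_0=-\pi/2+\eta,\qquad\theta_1=\pi/2+5\eta .
$$
Suppose the second inclusion fails infinitely often. Shadows are arcs. So, after passing to a subsequence and possibly reflecting $\Sigma$, we may assume that $u_{\gamma_i}>0$ on $[\theta_0,\theta_1]$. Define
$$
K_1=[\tfrac a3,\tfrac a2]\times[\eta,2\eta],\qquad K_2=[\tfrac a3,\tfrac a2]\times[\pi+3\eta,\pi+4\eta],\qquad F_i^j=z_{r_i}^{-1}(K_j).
$$
By Proposition 3.3, $m(F_i^j)/r_i\to|K_j|>0$.

*Step 1. For large $i$, the shadow of every line in $F_i^1\cup F_i^2$ contains $\theta_1$.*

For $w\in K_2$ we have $u_w(\theta_1)>0$, so Lemma 3.2 gives the claim for $F_i^2$. For $w\in K_1$ we have
$$
u_w(\theta_0)=0<u_z(\theta_0),\qquad u_w(0)\ge\frac{2\cos2\eta}{a}>u_z(0).
$$
Hence, for large $i$ and every $\sigma\in F_i^1$, the function $u_\sigma-u_{\gamma_i}$ is negative at $\theta_0$ and positive at $0$. So $\sigma$ meets $\gamma_i$ at an angular coordinate in $(\theta_0,0)$. If $u_\sigma(\theta_1)=0$, the same function would be negative at $\theta_1$. This would give a second intersection with angular coordinate in $(0,\theta_1)$, which is impossible.

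*Step 2. Fix $T>0$. For large $i$, every $\sigma\in F_i^1$ meets every $\tau\in F_i^2$, and the intersection lies outside $B(p,(a+T)r_i)$.*

For $w\in K_1$ and $w'\in K_2$, the functions $u_w$ and $u_{w'}$ are supported in the arcs
$$
[-\tfrac\pi2+\eta,\tfrac\pi2+2\eta]\qquad\text{and}\qquad[\tfrac\pi2+3\eta,\tfrac{3\pi}2+4\eta].
$$
These arcs are disjoint because $3\eta<\Theta-2\pi$. By Lemma 3.2, $\min\{u_\sigma,u_\tau\}\to0$ uniformly in $\theta$, $\sigma$ and $\tau$. Thus $\overline H_\sigma\cap\overline H_\tau$ misses $B(p,(a+T)r_i)$ for large $i$.

Both lines meet this ball, so neither $\sigma\subset H_\tau$ nor $\tau\subset H_\sigma$. By Step 1, $H_\sigma\cap H_\tau\neq\emptyset$. Lemma 2.2 shows that the lines meet, necessarily outside the ball.

*Step 3.* We bound distant intersections as in [CG, Proposition 6.1]. Apply Lemma 2.1 to $F_i^1\cup F_i^2\subset\Gamma_{ar_i}$ with $s=Tr_i$. Divide by $r_i^2$ and use Lemma 3.2. In the limit,
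$$
|K_1|\,|K_2|\le8\bigl(|K_1|+|K_2|\bigr)\frac{a^2}{T}.
$$
This is false for large $T$. ∎

For any line $\ell$, the angular coordinate of $\Psi_r^{-1}\ell(t)$ has limits $\xi_r^\pm(\ell)$ as $t\to\pm\infty$. They are the endpoints of $J_r(\ell)$ if $p\notin\ell$, and the directions of the two halves of $\ell$ if $p\in\ell$.

**Lemma 3.5.** *Suppose $r_i\to\infty$, $\ell_i\in\Gamma_{r_i}$ and $\xi^\pm_{r_i}(\ell_i)\to\xi^\pm$. Put*
$$
V=\{\phi:\min\nolimits_\pm|\phi-\xi^\pm|<\pi/2\},\qquad V'=\{\phi:\min\nolimits_\pm|\phi-\xi^\pm|>\pi/2\}.
$$

1. *We have $|\xi^+-\xi^-|\ge\pi$. Hence $|V|=2\pi$ and $|V'|=\Theta-2\pi$.*
2. *If $K\subset(0,\infty)\times V$ is compact, then for large $i$ every line in $z_{r_i}^{-1}(K)$ meets $\ell_i$.*
3. *If $K\subset(0,\infty)\times V'$ is compact, then for large $i$ no line in $z_{r_i}^{-1}(K)$ meets $\ell_i$.*

*Proof.* An end of a line $\ell$ lies in $H_\gamma$ if its limiting angle is in $J_r(\gamma)$. It lies outside $\overline H_\gamma$ if its limiting angle is outside $\overline{J_r(\gamma)}$.

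Suppose $|\xi^+-\xi^-|<\pi$, and let $\phi$ be the midpoint of the short arc between them. By Proposition 3.3 there are lines $\gamma_i$ with $z_{r_i}(\gamma_i)\to(2,\phi)$. For large $i$, Lemma 3.2 puts both ends of $\ell_i$ in $H_{\gamma_i}$, so $\ell_i\subset H_{\gamma_i}$ by convexity. But $H_{\gamma_i}$ misses $B(p,r_i)$. This contradiction proves part 1.

Now apply Proposition 3.4. In part 2, the two ends of $\ell_i$ lie on opposite sides of $\gamma$, by part 1. In part 3, they lie on the same side. ∎

## 4. Proofs of Theorems 3 and 1

*Proof of Theorem 3.* If $\Theta=2\pi$, then $M$ is Euclidean by Theorem A and the assertion is clear. If $\Theta=\infty$, Proposition 2.3 and (2) give, uniformly in $\ell$,
$$
\frac{m(\Gamma_r\cap X_\ell)}{m_r}\le\frac{80r^2}{\pi A(r)}\longrightarrow0 .
$$

Let $2\pi<\Theta<\infty$. Take any $r_i\to\infty$ and $\ell_i\in\Gamma_{r_i}$, and pass to a subsequence as in Lemma 3.5. Applying (E) to $(0,1)\times V$ and $(0,1)\times V'$ gives
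$$
\liminf\frac{m(\Gamma_{r_i}\cap X_{\ell_i})}{r_i}\ge2\pi,\qquad\liminf\frac{m(\Gamma_{r_i}\setminus X_{\ell_i})}{r_i}\ge\Theta-2\pi .
$$
The sum of the two ratios tends to $\Theta$, so the first tends to $2\pi$. This proves the uniform limit.

Averaging over $\ell\in\Gamma_r$ gives the limit of $P(r)$. If one line meets almost every line, then $2\pi/\Theta=1$ and Theorem A applies. ∎

*Proof of Theorem 1(a).* By Theorem A, $\Theta>2\pi$. Let $S$ be the set of points $x$ for which $(x,\ell)$ is a Playfair pair. All but one of the lines through a point of $S$ belong to $X_\ell$. So (1) and Proposition 2.3 give
$$
\pi\operatorname{Area}(S\cap B(p,r))\le2r\,m(\Gamma_r\cap X_\ell)\le80r^2 .
$$
This settles the case $\Theta=\infty$.

Let $\Theta<\infty$. By Theorem B, the upper density of $S$ does not depend on $p$, so we take $p\in\ell$. Choose $r_i\to\infty$ realizing the upper density, with $\xi^\pm_{r_i}(\ell)\to\xi^\pm$. Call a component $I$ of $\Sigma\setminus\{\xi^+,\xi^-\}$ *long* if $|I|>\pi$. At most one of the two components is not long. So the long components have total length at least $\Theta-\pi$.

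*Claim. If $I$ is long and $K\subset(0,\infty)\times I$ is compact, then $\Psi_{r_i}(K)$ misses $S$ for large $i$.*

Otherwise, along a subsequence, there are $x_i\to x=(\rho,\theta)\in K$ with $\Psi_{r_i}(x_i)\in S$. Since $I$ is long, there is a nonempty open interval of angles $\phi\in V'$ with $|\phi-\theta|<\pi/2$. For such a $\phi$, put $z=(\rho\cos|\phi-\theta|,\phi)$, so that $x\in L_z$.

Choose another point $y\in L_z$ close to $x$, and let $\gamma_i$ be the line through $\Psi_{r_i}(x_i)$ and $\Psi_{r_i}(y)$. By Lemma 3.1, the curves $\Psi_{r_i}^{-1}\gamma_i$ subconverge to an isometric copy of $\mathbb R$ through $x$ and $y$. Any such limit is $L_z$. Nearest points to the vertex converge to its unique nearest point, so $z_{r_i}(\gamma_i)\to z$.

By Lemma 3.5(3), $\gamma_i$ misses $\ell$ for large $i$. Two choices of $\phi$ therefore give two distinct lines through $\Psi_{r_i}(x_i)$ that miss $\ell$. This contradiction proves the claim.

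Let $I'\subset I$ be a closed arc. Lemma 3.1, applied to inscribed polygons, gives
$$
\liminf r_i^{-1}\operatorname{Length}\Psi_{r_i}(\{\rho\}\times I')\ge\rho|I'| .
$$
By the coarea formula and Fatou's lemma,
$$
\liminf r_i^{-2}\operatorname{Area}\Psi_{r_i}([\varepsilon,1]\times I')\ge\tfrac12(1-\varepsilon^2)|I'| .
$$
Exhaust the long components by such arcs and let $\varepsilon\to0$. By the claim,
$$
\liminf r_i^{-2}\operatorname{Area}(B(p,r_i)\setminus S)\ge\tfrac12(\Theta-\pi).
$$
Since $A(r_i)/r_i^2\to\Theta/2$, part (a) follows. ∎

*Proof of Theorem 1(b).* Let $F$ be the set of lines $\gamma$ for which $(p,\gamma)$ is a Playfair pair. Each of them meets at least one of two fixed lines through $p$. So $m(F\cap\Gamma_r)\le80r$ by Proposition 2.3. Together with (2), this settles the case $\Theta=\infty$.

Let $2\pi<\Theta<\infty$, and choose $r_i\to\infty$ realizing the upper limit. The shadow of a line in $F$ corresponds to an open half of $T^1_pM$. Hence the closures of any two such shadows intersect.

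Fix $\varepsilon>0$, and let $Y_i$ be the closure of
$$
\{\phi_{r_i}(\gamma):\gamma\in F,\ \varepsilon\le a_{r_i}(\gamma)\le1\}.
$$
By Proposition 3.4, $\operatorname{diam}Y_i\le\pi+o(1)$. Pass to a subsequence along which $Y_i$ converges in the Hausdorff sense to a compact set $Y$, possibly empty. Then $\operatorname{diam}Y\le\pi$.

We claim that $|Y|\le\pi$. If $Y$ is nonempty, the sets $Y$ and $Y+\Theta/2$ are at distance at least $\Theta/2-\pi>0$. The complement of their union therefore contains two disjoint arcs of at least that length. So $2|Y|\le\Theta-(\Theta-2\pi)=2\pi$.

Apply Proposition 3.3 to the products of $[\varepsilon,1]$ with small closed neighbourhoods of $Y$, and use (4). This gives
$$
\limsup m(F\cap\Gamma_{r_i})/r_i\le C_0\varepsilon+\pi .
$$
Since $m_r/r\to\Theta$ and $\varepsilon$ is arbitrary, part (b) follows. Optimality is shown in Section 7. ∎

## 5. The Burns–Knieper conjecture

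Green [Gr] proved that rays from a common point diverge when the curvature is bounded below. We need a substitute that requires no curvature bound.

**Lemma 5.1.** *If $c_1,c_2$ are distinct rays from a point $x$, then $d(c_1(t),c_2)$ is not $O(t^{1/2})$.*

*Proof.* Suppose it is. The triangle inequality gives $|s-t|\le d(c_1(t),c_2(s))$, so
$$
d(c_1(t),c_2(t))\le2d(c_1(t),c_2)=O(t^{1/2}).
$$
In particular, the rays are not opposite. They bound a convex sector $D$ of angle $\omega\in(0,\pi)$.

Let $\Delta_k\subset D$ be the triangle with vertices $x$, $c_1(k^2)$ and $c_2(k^2)$. The region $\Delta_{k+1}\setminus\Delta_k$ is bounded by a geodesic quadrilateral of perimeter $P_k=O(k)$. By Crofton's formula, the lines meeting this region have measure at most $2P_k$. Each has length at most $P_k/2$ inside it, because any two boundary points are at distance at most $P_k/2$. By Santaló's formula, the region has area at most $P_k^2/\pi$.

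Summing gives $\operatorname{Area}\Delta_k=O(k^3)$. The side of $\Delta_k$ opposite $x$ is at distance at least $k^2-O(k)$ from $x$. Therefore
$$
\operatorname{Area}(D\cap B(x,R))=O(R^{3/2}). \tag{5}
$$

Write the metric in polar coordinates about $x$ as $dt^2+j(t,\alpha)^2d\alpha^2$. On the part of $D$ where $R\le t\le2R$, Hölder's inequality gives
$$
(\omega R)^3\le\Bigl(\iint j\,dt\,d\alpha\Bigr)^2\iint j^{-2}\,dt\,d\alpha .
$$
By (5), the last integral is bounded below by a positive constant for all large $R$. Summing over $R=2^n$ yields
$$
\int_0^{2\pi}\int_1^\infty j^{-2}\,dt\,d\alpha=\infty. \tag{6}
$$

Along the same geodesics, let $y(t,\alpha)$ solve the scalar Jacobi equation with $y(-1,\alpha)=0$ and $\partial_ty(-1,\alpha)=1$. There are no conjugate points, so $y>0$ for $t>-1$. Constancy of the Wronskian gives $\partial_t(y/j)=-y(0,\alpha)/j^2$. Hence
$$
\int_1^\infty j^{-2}\,dt\le\frac{y(1,\alpha)}{y(0,\alpha)\,j(1,\alpha)} .
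$$
The right side is continuous in $\alpha$, which contradicts (6). ∎

*Proof of Theorem 2.* Let $\gamma\ne\ell$ be a line with $d(\gamma(t),\ell)=O(|t|^{1/2})$. We show that $(x,\ell)$ is a Playfair pair for every $x\in\gamma$.

First, $\gamma$ misses $\ell$. Otherwise we may arrange $\gamma(0)=\ell(0)$. As above,
$$
\min\nolimits_\pm d(\gamma(t),\ell(\pm t))\le2d(\gamma(t),\ell)=O(t^{1/2}).
$$
The sum of the two distances on the left is at least $2t$. By continuity, the same sign realizes the minimum for all large $t$. This contradicts Lemma 5.1.

Now parametrize $\gamma$ with $\gamma(0)=x$. Let $H$ be the open half-plane bounded by $\gamma$ that contains $\ell$. Suppose that a ray $c$ from $x$ into $H$ misses $\ell$. It divides $H$ into two sectors, and $\ell$ lies in one of them. After reversing $\gamma$ if necessary, this is the sector adjacent to $\gamma((-\infty,0])$.

For $t>0$, a shortest segment from $\gamma(t)$ to $\ell$ lies in $H$, apart from its initial point. It starts in the other sector, so it crosses $c$. Thus $d(\gamma(t),c)=O(t^{1/2})$, again contradicting Lemma 5.1.

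So every line through $x$ other than $\gamma$ meets $\ell$. Under the hypothesis of the theorem, the points forming a Playfair pair with $\ell$ therefore have upper density at least $1/2$. By Theorem 1(a), $M$ is flat. For the Burns–Knieper conjecture, take $\ell$ to be any leaf of the foliation. ∎

## 6. Proof of Theorem 4

The function $\beta_\ell$ is Lipschitz, so the lower limit does not depend on $p$. Take $p=\ell(0)$, and let $\ell_\pm$ be the two halves of $\ell$. Put $y=\ell(\pm t)$ in (3) and let $t\to\infty$. This gives
$$
m\{\gamma:x\in H_\gamma,\ \gamma\text{ meets }\ell_\pm\}=d(p,x)-b^\pm(x). \tag{7}
$$
The two families are disjoint. Subtracting their measures from $m\{\gamma:x\in H_\gamma\}=2d(p,x)$ gives
$$
\beta_\ell(x)=m\{\gamma:x\in H_\gamma,\ \gamma\cap\ell=\emptyset\}. \tag{8}
$$
There is nothing to prove if $\Theta=2\pi$.

**The case $2\pi<\Theta<\infty$.** Choose $r_i\to\infty$ realizing the lower limit, with $\xi^\pm_{r_i}(\ell)\to\xi^\pm$. Let $\theta_0$ be the midpoint of a component of $\Sigma\setminus\{\xi^+,\xi^-\}$ of length at least $\Theta/2$. Put $x_i=\Psi_{r_i}(1,\theta_0)$ and
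$$
U=\{(a,\phi):|\phi-\theta_0|<\kappa,\ 0<a<\cos|\phi-\theta_0|\}.
$$
For $z=(a,\phi)\in U$, we have $\phi\in V'$ and $u_z(\theta_0)>1$. By Lemmas 3.2 and 3.5, for large $i$ the lines with coordinates in a given compact subset of $U$ miss $\ell$ and separate $x_i$ from $p$. Now (E) and (8) give
$$
\liminf\beta_\ell(x_i)/r_i\ge|U|=2\sin\kappa .
$$

**The case $\Theta=\infty$.** Suppose that, for some $\varepsilon>0$ and arbitrarily large $r$, we have $\beta_\ell\le(2-\varepsilon)r$ on $\overline B(p,r)$.

The function $b^+-b^-$ has opposite signs at $\ell(r)$ and $\ell(-r)$. So there are points $x_1,x_2\in\partial B(p,r)$, on opposite sides of $\ell$, with
$$
b^+(x_j)=b^-(x_j)\le(1-\varepsilon/2)r .
$$
The four corresponding families in (7) each have measure at least $\varepsilon r/2$. Put $s=\varepsilon r/100$. Since $40s<\varepsilon r/2$, Proposition 2.3 shows that each family contains a line missing $B(p,s)$. Call these lines $\sigma_j^\pm$.

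The rays from $p$ meeting $\sigma_j^\pm$ form an arc of directions with no antipodal pair. This arc contains the directions of $x_j$ and of $\ell_\pm$, and hence the short arc between them. So every ray from $p$ meets one of the four lines. By transversality and compactness of $T^1_pM$, the complement of the four half-planes $H_{\sigma_j^\pm}$ is bounded.

This complement contains $B(p,s)$. Hence every line in $\Gamma_s$ meets one of the four lines, and Proposition 2.3 gives $m_s\le160s$. As $s$ is arbitrarily large, (2) contradicts $\Theta=\infty$. ∎

## 7. Optimality

Fix $\Theta\in(2\pi,\infty)$. Give $\mathbb R^2$ the metric $dt^2+f(t)^2d\alpha^2$, where $f$ is smooth and convex, $f(t)=t$ near $0$, and $f'=\Theta/2\pi$ for $t\ge1$. The curvature is nonpositive, so there are no conjugate points. Outside the central disc $\{t\le1\}$, this plane is isometric to the exterior of a ball about the vertex of the cone of angle $\Theta$.

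**Theorem 1(a).** For large $a$, the line $\ell=L_{(a,\phi)}$ bounds a Euclidean half-plane. From every point of that half-plane, $\ell$ has visual angle $\pi$. The half-plane has density $\pi/\Theta$, so equality holds.

**Theorem 1(b).** Given a small $\varepsilon>0$, choose $p$ so far from the centre that the rays from $p$ meeting the central disc fill an angle $\varepsilon$. The remaining rays sweep out a flat sector of angle $2\pi-\varepsilon$. Every straight line contained in this sector forms a Playfair pair with $p$. Those in $\Gamma_r$ have measure $(\pi-\varepsilon)r$, so the density is at least $(\pi-\varepsilon)/\Theta$.

Letting $\Theta\downarrow2\pi$ shows that the threshold $1/2$ cannot be lowered in either statement.

**Theorem 4.** Let $p$ be the centre and $\ell(0)=p$. Put $k(\theta)=-\cos\min\{\theta,\pi\}$. We have
$$
\beta_\ell(x)\le d(x,\ell(Tr))+d(x,\ell(-Tr))-2Tr .
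$$
Divide by $r$, and let $r\to\infty$ and then $T\to\infty$. The cone distance formula gives
$$
\limsup_{r\to\infty}\frac1r\max_{\overline B(p,r)}\beta_\ell\le\max_{0\le\theta\le\Theta/2}\bigl(k(\theta)+k(\Theta/2-\theta)\bigr).
$$
For $\theta\le\Theta/4$ we have $\Theta/2-\theta\ge\max\{\theta,\pi-\theta\}$, so $k'(\theta)\ge k'(\Theta/2-\theta)$. The maximum is therefore $2k(\Theta/4)=2\sin\kappa$. For $\Theta=\infty$, optimality follows from $\beta_\ell(x)\le2d(x,\ell)$.

**The absence of conjugate points is needed for the one-line results.** Consider $dx^2+f(x,y)^2dy^2$, where $f-1$ is compactly supported, $f_{xx}\not\equiv0$, and $f-1$ is so $C^1$-small that no geodesic is trapped. This metric is not flat. The horizontal lines are geodesics at finite Hausdorff distance from each other.

Every other geodesic is transverse to them, and is eventually straight and nonhorizontal at both ends. It therefore crosses every horizontal line. Thus Playfair's axiom holds for each horizontal line at every point off it.
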